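# The second-order Brunet–Derrida correction to the speed of noisy fronts, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunet, Derrida, Mueller and Munier conjectured in 2006 that a one-dimensional pulled front with population size $N$ has speed $v_*-\chi/(\log N+3\log\log N)^2$, up to smaller terms. We prove this, with error $O((\log N)^{-3})$, for the stochastic Fisher–KPP equation, for $N$-particle branching Brownian motion, and for continuous-time $N$-particle branching random walks. We also treat saturated birth processes in $\mathbb R^d$, where the constant $3$ becomes $3(d+1)/2$. As consequences, we prove the conjecture of Bezborodov, Di Persio, Krüger, Lebid and Ożański on truncated birth rates, with the sharp rate, and disprove their superadditivity conjecture.

## 1. Introduction

### 1.1 Models

In the *free process*, every particle gives birth at rate 1, independently of the others. We consider two cases.

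* **Diffusive case** ($d=1$). Particles perform Brownian motions with generator $\partial_x^2$, and a child is born at its parent's position. Put $\kappa(\theta)=1+\theta^2$.
* **Jump case** ($d\ge1$). Particles do not move, and a child is displaced from its parent according to a probability density $a$ on $\mathbb R^d$. We assume that $a$ is radial, bounded, compactly supported, and bounded away from zero near the origin. Put $\kappa(\theta)=\int e^{\theta u_1}a(u)\,du$.

Let $\theta_*>0$ minimise $\kappa(\theta)/\theta$, and set
$$v_*=\kappa(\theta_*)/\theta_*,\qquad \chi=\tfrac{\pi^2}{2}\,\theta_*\kappa''(\theta_*).$$
We study three ways to regulate the population.

**(I) Selection** ($d=1$, either case). Whenever there are $N+1$ particles, the leftmost is deleted. These systems are the $N$-BBM and the continuous-time $N$-BRW.

**(II) Coalescence** (diffusive case). Each pair of particles coalesces at rate $1/N$ with respect to its intersection local time $\ell_t=\int_0^t\delta_0(x_i(s)-x_j(s))\,ds$.

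**(III) Saturated births** (jump case, any $d$). In configuration $\eta$, particles are born at $z$ with intensity
$$b(z,\eta)=N\psi\big(a*\eta(z)/N\big),\qquad a*\eta(z)=\sum_{z'\in\eta}a(z-z').$$
Here $\psi\ge0$ is nondecreasing and
$$u-Au^2\le\psi(u)\le\min\{u,\ A+\rho u\}.$$
The constant $A$ is arbitrary, and $\rho=\rho(a)>0$ is the small constant fixed in Section 2. The choice $\psi(u)=u\wedge1$ gives the truncated birth process of [1].

Let $R(\eta)$ be the largest first coordinate in $\eta$. Start (I) with $N$ particles at the origin, and (II) and (III) with one. In each model $R(\eta_t)/t$ converges in probability to a constant $v_N$. For (I), see [7, Theorem 2] and [4, Section 2.1]. For (III), this follows from the shape theorem of [1], and $v_N$ is the radius of the limiting ball.

For (II), $v_N$ is the front speed of the stochastic Fisher–KPP equation
$$\partial_tu=\partial_x^2u+u(1-u)+\sqrt{u(1-u)/N}\;\dot W. \tag{1.1}$$
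Indeed, let $u_0$ be continuous and $[0,1]$-valued, equal to $1$ on $(-\infty,-c]$ and to $0$ on $[c,\infty)$. For large $N$, Mueller and Sowers [14] proved that $t^{-1}\sup\{x:u(t,x)>0\}$ converges almost surely to a constant, and that the width of the interface converges in law. Shiga's duality [16] (see also [13, Section 1]) gives
$$\mathbb P(R(\eta_t)\ge x+c)\le \mathbb E\,u(t,x)\le \mathbb P(R(\eta_t)>x-c).$$
Hence $R(\eta_t)/t$ converges in probability to the same constant.

### 1.2 Previous results

Brunet and Derrida [5] predicted that $v_*-v_N\sim\chi/\log^2N$. Brunet, Derrida, Mueller and Munier [6] then predicted that rare large fluctuations replace $\log N$ by $\log N+3\log\log N$. The best rigorous results known to us are the following.

* Bérard and Gouéré [2] proved the leading correction for discrete-time branching random walks with selection. The corresponding result for the $N$-BBM has error $o((\log N)^{-2})$; see [4, 12].
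* Mueller, Mytnik and Quastel [13] proved $v_N=2-\pi^2/\log^2N+O(\log\log N/\log^3N)$ for a class of equations containing (1.1). Their bounds do not determine the sign of the last term.
* Maillard [10] proved the predicted behaviour of the $N$-BBM on the time scale $\log^3N$, for a specific initial law. As he points out, this does not determine $v_N$. The second-order term of $v_N$ is recorded as open in [8].
* In dimension $d\ge2$, Maillard and Penington [11] proved convergence to the free speed, without a rate, for a model with local competition.

For the truncated birth process, [1, Conjecture 5.1] asserts that $v_N\to v_*$ and raises the question of the rate.

### 1.3 New results

**Theorem.** *In each of the models* (I), (II) *and* (III), *as $N\to\infty$,*
$$v_N=v_*-\frac{\chi}{L^2}+O(L^{-3}),\qquad L=\log N+\frac{3(d+1)}2\log\log N .$$

In particular, the front speed of (1.1) is
$$v_N=2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big),$$
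as conjectured in [6]. Dividing by $\sqrt2$ gives the speed of the $N$-BBM with standard Brownian motions. We know of no earlier prediction of the coefficient for $d\ge2$.

No formula independent of $\psi$ can have error $o(L^{-3})$. Indeed, replacing $\psi(u)$ by $n\psi(u/n)$ multiplies $N$ by $n$, and for a large constant $n$ this changes the speed by order $L^{-3}$. We do not address the predictions of [6] on the variance and higher cumulants of the front position.

Write $v(b)$ for the speed of the birth process with rate $b$.

**Corollary.** *(i) Conjecture 5.1 of* [1] *holds. For $d=1$ and $b=N\wedge\sum_{z'\in\eta}\mathbf 1\{|z-z'|\le1\}$,*
$$v(b)=s_*-\frac{\pi^2s_*(\theta_*^2-2)}{2(\log N+3\log\log N)^2}+O\big((\log N)^{-3}\big),$$
*where $\tanh\theta_*=\theta_*/2$ and $s_*=2\sinh\theta_*/\theta_*^2\approx1.81$.*

*(ii) Conjecture 5.2 of* [1], *that $v(b_1)+v(b_2)\le v(b_1+b_2)$, is false in every dimension.*

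*Proof.* For (i), take $a=\frac12\mathbf 1_{[-1,1]}$, replace $N$ by $N/2$, and speed up time by a factor of 2.

For (ii), take $b_1=(1-\rho)(N\wedge a*\eta)$ and $b_2=\rho\,a*\eta$. Both satisfy the assumptions of [1], and $b_1+b_2$ is of type (III). Since $b_2\ge\rho(N'\wedge a*\eta)$ for every $N'$, monotonicity and the Theorem give $v(b_2)\ge\rho v_*$. Hence, for large $N$,
$$v(b_1)+v(b_2)-v(b_1+b_2)\ge\rho\chi L^{-2}-O(L^{-3})>0.\qquad\square$$

### 1.4 Method

The following heuristic explains the value of $L$. Particles get a distance $L$ ahead of the saturated region at rate $Ne^{-L}$ per unit area. The relevant time scale is $L^3$, so the relevant transverse length is $L^{3/2}$. Requiring one such event per space-time cell gives $e^L\asymp NL^{3+3(d-1)/2}$.

For $d=1$ this picture is due to [6]. We take the strip with an exponential-sine weight from [3], the idea of moving a barrier after a breakout from [10], and the order coupling from [2].

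Our upper bound uses a single Lyapunov function of the particles and a curved wall, which does not increase when a breakout raises the wall. Our lower bound controls the effect of regulation by a fractional moment, simultaneously for a range of strip widths. Both estimates can be iterated indefinitely, which is what gives access to the speed.

## 2. Preliminaries

Rescale space so that $\theta_*=1$. Then $\kappa(1)=\kappa'(1)=v_*$. In (III) this multiplies $N$ by a constant, which does not affect the Theorem.

Let $r\ge1$ bound the displacement of a child, and set $\rho=\min\{1/2,\ v_*e^{-4r}/4\}$. Put
$$m=d-1,\qquad \beta=3+\tfrac{3m}2,\qquad\text{so that}\qquad e^L\asymp NL^\beta. \tag{2.1}$$

We write points as $z=(x,y)\in\mathbb R\times\mathbb R^m$, and similarly $z'=(x',y')$ and $z_i=(x_i,y_i)$. Subtracting a number from a point or configuration shifts the first coordinate. We write $\langle f,\eta\rangle=\sum_{z\in\eta}f(z)$. Configurations are finite, and have at most $N$ particles in (I). Constants $c,C>0$ do not depend on $N$ or on the configuration, and $N$ is always large.

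Each model is obtained from the free process by *regulatory deletions*. A deleted particle is discarded together with its later descendants.

* In (II), each pair carries Poisson marks of intensity $d\ell/N$. At a mark between two retained particles, one of them is deleted.
* In (III), a child born at $z$ is retained with probability $\psi(u)/u$, where $u=a*\eta(z)/N$.

In particular, $\mathbb E\langle e^x,\eta_t\rangle\le e^{v_*t}\langle e^x,\eta_0\rangle$. So the variables $(R(\eta_t)/t)_+$, $t\ge1$, are uniformly integrable.

In (II) and (III), let $\zeta\preceq\eta$ mean $\zeta\subset\eta$. In (I), let it mean $\zeta([x,\infty))\le\eta([x,\infty))$ for all $x$.

**Lemma 1.** *Let $\zeta\preceq\eta$. Let $\xi'_t$ be the model started from $\zeta$ with additional non-anticipating deletions, applied before the regulatory ones. It can be coupled with the model $\eta_t$ started from $\eta$ so that $\xi'_t\preceq\eta_t$ for all $t$.*

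*Proof.* In (I), match particles by rank from the right. Give matched particles the same increments, birth times and displacements, and rematch after each event. A deletion from $\eta_t$ preserves the order because $\xi'_t$ keeps at most $N$ particles.

In (II), colour $\zeta$ red and the rest of $\eta$ blue. Children inherit colours, a red–blue coalescence leaves a red particle, and an additional deletion turns a red particle blue. The red particles form $\xi'$.

In (III), $b$ is increasing in $\eta$, so we can thin a common Poisson process as in [1, Section 6]. $\square$

Keeping only the rightmost initial particle and deleting all newborns gives
$$\big\|(R(\eta_0)-R(\eta_t))_+\big\|_2\le\sqrt{2t}. \tag{2.2}$$

Let $\mathcal A$ generate the mean semigroup of the free process. Thus $\mathcal Af=f''+f$ in the diffusive case and $\mathcal Af=a*f$ in the jump case.

**Lemma 2.** *For large $\Lambda$ there are real numbers*
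$$\theta_\Lambda=1+O(\Lambda^{-2}),\qquad V_\Lambda=v_*-\chi\Lambda^{-2}+O(\Lambda^{-4}),$$
*such that $H_\Lambda(x)=\Lambda e^{\theta_\Lambda x}\sin(\pi x/\Lambda)$ satisfies $\mathcal AH_\Lambda=V_\Lambda H_\Lambda'$ everywhere.*

*Proof.* The analytic function $F(\theta)=\kappa(\theta)/\theta$ has $F'(1)=0$ and $F''(1)=\kappa''(1)>0$. The function $\omega^{-1}\operatorname{Im}F(\theta+i\omega)$ is smooth, is even in $\omega$, and equals $F'(\theta)$ at $\omega=0$. By the implicit function theorem it vanishes at some $\theta=1+O(\omega^2)$. At that point
$$V:=F(\theta+i\omega)=v_*-\tfrac12\kappa''(1)\omega^2+O(\omega^4)$$
is real, and $(\mathcal A-V\partial_x)e^{(\theta+i\omega)x}=0$. Take $\omega=\pi/\Lambda$ and imaginary parts. $\square$

## 3. The upper bound

### 3.1 A density bound

**Lemma 3.** *In* (I) *and* (II), *$\mathbb E_\eta\,\eta_1([x,x+1])\le CN$ for all $x$ and all $\eta$.*

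*Proof.* Only (II) needs proof. Let $w(x)=e^{-|x|}$ and $\tau\le1$. Partition $\mathbb R$ into intervals of length $\sqrt\tau$. In each interval, split the initial particles into groups of size $n=\lfloor\epsilon N/\sqrt\tau\rfloor$, leaving fewer than $n$ ungrouped. Here $\epsilon$ is a small constant. The ungrouped particles have total $w$-weight at most $CN/\tau$.

For two particles in one group, the free paths satisfy $\mathbb E\ell_\tau\ge c\sqrt\tau$ and $\mathbb E\ell_\tau^2\le C\tau$. So a given pair is marked by time $\tau$ with probability at least $c\sqrt\tau/N$. By Cauchy–Schwarz, two distinct pairs are both marked with probability at most $C\tau/N^2$. The expected number of marked pairs in a group that meet no other marked pair of that group is therefore at least
$$\binom n2\Big(\frac{c\sqrt\tau}N-\frac{2nC\tau}{N^2}\Big)\ge c'n,$$
if $\epsilon$ is small enough. These pairs are disjoint, and each has lost a member by time $\tau$.

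Initial weights within a group differ by a factor of at most $e$. Motion and births add at most $C\sqrt\tau\langle w,\eta\rangle$ to the expected weight. Hence there are constants $\gamma\in(0,1)$ and $\tau_0>0$ such that
$$\mathbb E_\eta\langle w,\eta_\tau\rangle\le\gamma\langle w,\eta\rangle+CN/\tau\qquad(\tau\le\tau_0).$$

Choose $q\in(\gamma,1)$ with $1-q\le\tau_0$, and put $u_i=\mathbb E_\eta\langle w,\eta_{q^i}\rangle$. Then $u_i\le\gamma u_{i+1}+CNq^{-i}$ and $u_i\le e|\eta|$. Iterating gives $u_0\le CN\sum_i(\gamma/q)^i\le C'N$. Translation invariance finishes the proof. $\square$

### 3.2 The Lyapunov function

In the rest of this section $H=H_L$, $V=V_L$ and $G(x)=e^{-x/2}H(x)$. Since
$$-\frac1{L-x}\le\frac\pi L\cot\frac{\pi x}L\le\frac1x\qquad(0<x<L),$$
we have
$$\tfrac15\le G'/G\le2\quad\text{and}\quad|G''|\le CG\qquad\text{on }[1,L-4]. \tag{3.1}$$
Let $\bar G$ equal $G$ on $[1,L-6]$, extended continuously by constants on both sides. It is nondecreasing and bounded below by $c>0$.

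Let $\Phi(y)=(1+|y|^2/L^3)^{-m}$. A *wall* is a function $W:\mathbb R^m\to\mathbb R$ such that $e^{W/2}$ is a finite positive linear combination of translates of $\Phi$. The inequalities $|\nabla\Phi|\le CL^{-3/2}\Phi$ and $|\nabla^2\Phi|\le CL^{-3}\Phi$ pass to such combinations. So every wall satisfies
$$|\nabla W|\le CL^{-3/2},\qquad|\nabla^2W|\le CL^{-3}. \tag{3.2}$$
When $d=1$, a wall is a number and integrals over $y$ are omitted.

We will fix a large constant $B$, and then a small constant $\varepsilon=\varepsilon(B)$. Put $K=\varepsilon e^LL^{-3m/2}$, so that $K\asymp NL^3$ by (2.1). Define
$$f_W(z)=e^{x/2}\,\bar G(x-W(y)),\qquad M(\eta,W)=K\int e^{W(y)/2}dy+\langle f_W,\eta\rangle .$$
Raising the wall does not increase $f_W$. Also
$$M(\eta,W)\ge c\,e^{R(\eta)/2}. \tag{3.3}$$
Call $W$ *admissible* for $\eta$ if $x-W(y)\le L-B$ for all $z\in\eta$.

**Lemma 4.** *Let $B\ge6$ and let $\varepsilon(B)$ be small. For every $\eta$ and every wall $W$, there is a wall $W'$ admissible for $\eta$ with $M(\eta,W')\le M(\eta,W)$.*

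*Proof.* Suppose $z_0\in\eta$ has $x_0-W(y_0)>L-B$. Add $e^{(x_0-L+B+1)/2}\Phi(y-y_0)$ to $e^{W/2}$. The particle is now at most $L-B-1$ ahead of the wall. By (3.1), its weight has fallen by at least
$$e^{x_0/2}\big(G(L-B)-G(L-B-1)\big)\ge c_B\,e^{(x_0+L)/2}.$$
No other weight has increased. Since $\int\Phi\le CL^{3m/2}$, the first term of $M$ has increased by at most $\varepsilon C_Be^{(x_0+L)/2}$. Take $\varepsilon\le c_B/C_B$ and repeat. Each particle is treated at most once. $\square$

**Lemma 5.** *Let $s=1$ in the diffusive case and $s=L^{-3}$ in the jump case. If $B$ is a large enough constant and $W$ is admissible for $\eta$, then*
$$\mathbb E_\eta M(\eta_s-Vs,\,W)\le(1+CsL^{-3})\,M(\eta,W).$$

*Proof.* Write $f=f_W=f^++f^-$, where $f^+=f\,\mathbf 1\{x-W(y)>2B\}$. Since $N\le CKL^{-3}$, it suffices to prove
$$\mathbb E_\eta\langle f,\eta_s-Vs\rangle\le(1+CsL^{-3})\langle f,\eta\rangle+CsN\int e^{W/2}. \tag{3.4}$$
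By (3.1) and (3.2), $\log f$ is 4-Lipschitz and $\partial_x\log f\ge1/2$.

*Diffusive case.* By translation we may take $W=0$. By Lemma 3, $f^-$ contributes at most $CN$ to the left side of (3.4). For $f^+$ we use the free process, whose mean density at time 1 in the moving frame is
$$\gamma_x(x')=e\,(4\pi)^{-1/2}e^{-(x'-x+V)^2/4}.$$
It remains to show that $\int f^+\gamma_x\le f(x)$ for $x\le L-B$.

If $x\le B$, then for large $B$,
$$\int f^+\gamma_x\le f(x)\int_B^\infty e^{1+4u-u^2/4}du\le f(x).$$

If $B\le x\le L-B$, then $f(x)=H(x)=\int H\gamma_x$ by Lemma 2. So we need $\int D\gamma_x\le0$, where $D=f^+-H$. We have $D\le0$ on $[0,L-4]$. Moreover, with constants independent of $B$:

* $D\le C$ on $(-\infty,0]$, and $D\le-c$ on $[1,2]$;
* $D(L-4+u)\le Ce^{L+2u}$ for $u\ge0$, and $D\le-ce^L$ on $[L-5,L-4]$.

The logarithmic derivative of $\gamma_x$ is at least $B/4$ on $(-\infty,2]$ and at most $-B/4$ on $[L-5,\infty)$. Therefore, for large $B$,
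$$\int D\gamma_x\le(C/B-c)\big(\gamma_x(0)+e^L\gamma_x(L-4)\big)\le0 .$$

*Jump case.* In both (I) and (III), the birth intensity is at most $\min\{a*\eta,\ CN+\rho\,a*\eta\}$. Put $g=a*(f^++\rho f^-)$, so that $g\le a*f\le e^{4r}f$. Since $\int f^-\le C\int e^{W/2}$, births add $f$-weight at rate at most
$$\langle g,\eta_t\rangle+CN\int e^{W/2}.$$
For $t\le s$, comparison with the free process gives
$$\mathbb E\langle g,\eta_t\rangle\le\langle e^{t\mathcal A}g,\eta\rangle\le\langle g,\eta\rangle+Cs\langle f,\eta\rangle.$$
Deletions and the shift by $-Vs$ only reduce weights. So the left side of (3.4) is at most
$$\langle f(\cdot-Vs)+sg,\ \eta\rangle+Cs^2\langle f,\eta\rangle+CsN\int e^{W/2}.$$
It remains to check that
$$f(z-Vs)+sg(z)\le(1+Cs^2)f(z)\qquad\text{when }x-W(y)\le L-B. \tag{3.5}$$

Take $B\ge2r+6$. If $x-W(y)\le B$, then $f^+$ vanishes within distance $r$ of $z$. Hence $g(z)\le\rho e^{4r}f(z)\le v_*f(z)/4$. Since $f(z-Vs)\le e^{-Vs/2}f(z)$, (3.5) follows.

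If $B\le x-W(y)\le L-B$, then $f=e^{W/2}H(x-W)$ within distance $r$ of $z$. There $|\partial_x^2f|\le Cf$ and $|\nabla_y^2f|\le Csf$, by (3.1) and (3.2). In the integral $a*f(z)$, expand to second order in the transverse displacement. The linear term vanishes because $a$ is radial. Lemma 2 then gives
$$g(z)\le a*f(z)\le V\partial_xf(z)+Csf(z).$$
Also $f(z-Vs)\le f(z)-Vs\,\partial_xf(z)+Cs^2f(z)$. These two bounds give (3.5). $\square$

**Proof of the upper bound.** Apply Lemmas 4 and 5 alternately. This produces adapted walls $W_n$, admissible for $\eta_{ns}-Vns$, with
$$\mathbb E\,M(\eta_{ns}-Vns,\,W_n)\le e^{CnsL^{-3}}M(\eta_0,W_0).$$
By (3.3) and Markov's inequality, $\mathbb P\big(R(\eta_{ns})>(V+3CL^{-3})ns\big)\to0$ as $n\to\infty$. Hence
$$v_N\le V_L+CL^{-3}. \tag{3.6}$$

## 4. The free process in a strip

Let $T=L^3$ and $\Lambda\in[L/2,L]$. Work in the frame moving at speed $V_\Lambda$. Let $\xi_t$ be the free process with particles killed outside the strip $\{0<x<\Lambda\}$. Let $P_t(z,dz')$ be its mean kernel, taken to be zero for $z$ outside the strip. Define
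$$Q_t(z,dz')=e^{x'-x}P_t(z,dz'),\qquad\phi(x)=1+\min(x,\Lambda-x),\qquad h(x)=e^x\phi(x).$$
The function $h$ is increasing on $(0,\Lambda)$. Put $p=1/d$, $\delta=L^{-3/4}$, and
$$U(z)=\{z':\ x'\ge x-2r,\ |y'-y|\le2r\}.$$
Finally, let
$$k_0(t)=(1+t\wedge L^2)^{-3/2},\qquad k(t)=\begin{cases}t^{-1/2},&t<1,\\ k_0(t)\,t^{-m/2},&t\ge1.\end{cases}$$
Note that $\int_0^Tk_0\le C$.

**Lemma 6.** *For $0<t\le T$ and $z,z'$ in the strip, the following hold.*

(a) *$P_th(z)\le Ch(x)$. If $1\le x\le\Lambda-1$, then also $P_th(z)\ge ch(x)$.*

(b) *$Q_t(z,\{z'':|x''-x'|\le1\})\le C\phi(x)\phi(x')k_0(t)$.*

(c) *$P_t(z,U(z'))\le Ch(x)\,e^{-x'}\phi(x')\,k(t)$. In the diffusive case the same bound holds for the density of $P_t(z,\cdot)$ at $x'$.*

(d) *If $t\le L^{3/2}$, then $\int Q_t(z,dz')e^{-\delta x'}\le Ce^{-\delta x}$.*

*Proof.* Put $\lambda=v_*-V_\Lambda=O(L^{-2})$. The operator
$$g\mapsto e^{-x}(\mathcal A-V_\Lambda\partial_x)(e^xg)-\lambda g$$
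generates a Lévy process $(X,Y)$. In the jump case its jump measure is $e^{u_1}a(u)du$. Since $\kappa'(1)=v_*$, we have $X_t=x+\bar X_t+\lambda t$. Here $\bar X$ is centred and nondegenerate, has all exponential moments, and does not depend on $\Lambda$. If $\sigma$ is the exit time from the strip, the many-to-one formula reads
$$Q_t(z,\cdot)=e^{\lambda t}\,\mathbf P_z\big((X_t,Y_t)\in\cdot,\ \sigma>t\big).$$
Part (d) follows from $\mathbf Ee^{-\delta\bar X_t}\le e^{C\delta^2t}$.

(a) We have $X_\sigma\in[-r,0]\cup[\Lambda,\Lambda+r]$, where $H_\Lambda\le0$. Optional stopping for the martingale $e^{\lambda t-X_t}H_\Lambda(X_t)$ gives $P_tH_\Lambda\ge H_\Lambda$. This proves the lower bound, since $H_\Lambda\le Ch$ on the strip and $H_\Lambda\ge ch$ on $[1,\Lambda-1]$.

For the upper bound use $\tilde H(x)=H_{\Lambda+2r}(x+r)$, which is nonnegative on $[-r,\Lambda+r]$. On the strip, $\tilde H\asymp h$ and
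$$(\mathcal A-V_\Lambda\partial_x)\tilde H=(V_{\Lambda+2r}-V_\Lambda)\tilde H'\le CL^{-3}\tilde H .$$
Optional stopping gives $P_t\tilde H\le e^{Ct/L^3}\tilde H$.

(b) We use two classical bounds for centred nondegenerate random walks of finite variance, the ballot estimate [9] and the concentration inequality [15, Chapter III]. For $t\ge1$ and $u\ge0$ they give
$$\mathbf P\Big(\inf_{s\le t}(\pm\bar X_s)\ge-u\Big)\le\frac{C(1+u)}{\sqrt t},\qquad\sup_w\mathbf P(|\bar X_t-w|\le1)\le\frac C{\sqrt t}.$$

The claim is trivial for $t\le3$. Let $3\le t\le L^2$, so that $\lambda t\le C$. Split $[0,t]$ into thirds. The event $\{\sigma>t,\ |X_t-x'|\le1\}$ implies, for all $s\le t/3$,
$$-x-C\le\bar X_s\le\Lambda-x+C,\qquad x'-\Lambda-C\le\bar X_t-\bar X_{t-s}\le x'+C.$$
These two conditions are independent. Their probabilities are at most $C\phi(x)/\sqrt t$ and $C\phi(x')/\sqrt t$. Given the outer thirds, the middle increment must lie in a prescribed interval of length 2, which has probability at most $C/\sqrt t$. This proves (b) for $t\le L^2$.

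For $t>L^2$, write $Q_t=Q_{t-L^2}Q_{L^2}$ and use $Q_{t-L^2}\phi\le C\phi$, which is (a).

(c) We first show that
$$Q_t\big(z,\{z'':|x''-x'|\le1,\ |y''-y'|\le2r\}\big)\le C\phi(x)\phi(x')k(t). \tag{4.1}$$
By (b), we may assume $m\ge1$ and $t\ge1$. The jump measure is a positive multiple of Lebesgue measure on a small centred cube, plus a nonnegative remainder. Call the jumps from the first part special.

Condition on everything except the transverse components of the special jumps. This determines $X$ and $\sigma$. If there are $n\ge ct$ special jumps, then $Y_t$ is a translate of a sum of $n$ independent uniform vectors, so its density is at most $Ct^{-m/2}$. By (b), this case contributes at most the right side of (4.1). For small $c$, the case $n<ct$ contributes at most $e^{\lambda t-c't}\le Ck(t)$. This proves (4.1).

Now sum (4.1) over the unit slabs covering $U(z')$. Using $P_t(z,dz'')=e^{x-x''}Q_t(z,dz'')$ and $\phi(x'')\le\phi(x')(1+|x''-x'|)$ gives the first claim of (c).

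In the diffusive case, $Q_t$ has density at most $Ct^{-1/2}$ for $t\le2$. For $t>2$, write $Q_t=Q_{t-1}Q_1$ and combine (b) with the Gaussian bound on the density of $Q_1$. $\square$

Summing (b) over unit slabs gives
$$\int Q_t(z,dz')\,\phi(x')^2\big(e^{-px'/2}+e^{-p(\Lambda-x')/2}\big)\le C\phi(x)k_0(t). \tag{4.2}$$

The next lemma produces the exponent $\beta$ in the lower bound.

**Lemma 7.** *For $z$ in the strip,*
$$I(z):=\int_0^Tk(t)^p\int Q_t(z,dz')\,\phi(x')^{1+p}e^{-px'}\,dt\ \le\ C\phi(x)L^{-p\beta}+CL^4e^{-\delta x}.$$

*Proof.* By Lemma 6(d), times $t\le L^{3/2}$ contribute at most $CL^4e^{-\delta x}$. By (4.2), the remaining times contribute at most $C\phi(x)\int_{L^{3/2}}^Tk_0k^p$. Since $p\beta=\frac32(1+\frac1d)$ and $pm/2<1$,
$$\int_{L^{3/2}}^{L^2}k_0k^p\le\int_{L^{3/2}}^\infty t^{-2-1/d}dt\le L^{-p\beta},$$
$$\int_{L^2}^Tk_0k^p\le L^{-3-3p}\int_0^{L^3}t^{-pm/2}dt\le CL^{-p\beta}.\qquad\square$$

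For $\alpha\in(0,1/10)$, put $h_0=h\,\mathbf 1_{[3\alpha\Lambda,(1-3\alpha)\Lambda]}$. Lemma 6(b) gives
$$P_T(h-h_0)\le CL^{-3}(1+\alpha\Lambda)^3h .$$
By Lemma 6(a), we can therefore fix $\alpha$, independently of $N$ and $\Lambda$, so that
$$P_Th_0(z)\ge c_1h(x)\qquad(1\le x\le\Lambda-1). \tag{4.3}$$

## 5. The lower bound

Call a configuration $\zeta$ a *$w$-seed* if all its particles satisfy $x-w\in[\alpha L,(1-\alpha)L]$ and
$$L\sum_{z\in\zeta}e^{x-w}\ge e^L.$$
There is no condition on the transverse coordinates. Let
$$S(\eta)=\sup\{w:\ \zeta\preceq\eta\text{ for some $w$-seed }\zeta\},\qquad\sup\emptyset=-\infty .$$
Then $S$ is increasing for $\preceq$, and $S\le R$.

**Proposition 8.** *Suppose $\eta$ dominates a $0$-seed. For all $0\le j\le10d\log L$,*
$$\mathbb P_\eta\big(S(\eta_T)<V_LT-C(1+j)\big)\le Ce^{-pj}.$$

*Proof.* Use the strip of width $\Lambda=L-2j$. On the seed, $h(x)\asymp Le^x$, and each particle has weight $o(e^{L-j})$. So the seed contains a configuration $\zeta$ with
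$$Z:=\langle h,\zeta\rangle\asymp e^{L-j}.$$
Start $\xi$ from $\zeta$. Let $\xi'\subset\xi$ be the regulated model started from $\zeta$, also killed outside the strip. By Lemma 1 it suffices to find a suitable seed in $\xi'_T$.

Let $\Pi(z';dz_1,dz_2)$ be the sum of the laws of (parent, child) and (child, parent) at a birth from $z'$. It has mass 2, and $z_1,z_2$ lie within distance $r$ of $z'$.

*Step 1: concentration without regulation.* By (4.3), $\mathbb E\langle h_0,\xi_T\rangle\ge c_1Z$. For one initial particle $z_0$, the second-moment formula is
$$\mathbb E_{z_0}\langle h_0,\xi_T\rangle^2=P_T(h_0^2)(z_0)+\int_0^T\!du\!\int\! P_u(z_0,dz')\!\int\!\Pi(z';dz_1,dz_2)\,P_{T-u}h_0(z_1)\,P_{T-u}h_0(z_2).$$
By Lemma 6(a), the innermost integral is at most $Ch(x')^2$. By (4.2), $P_u(h^2)\le Ce^\Lambda k_0(u)h$. Different initial particles are independent, so $\operatorname{Var}\langle h_0,\xi_T\rangle\le Ce^\Lambda Z$. Chebyshev's inequality gives
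$$\mathbb P\big(\langle h_0,\xi_T\rangle<c_1Z/2\big)\le Ce^\Lambda/Z\le Ce^{-j}. \tag{5.1}$$

*Step 2: the loss due to regulation.* Let $\mathcal D$ be the sum of $h$ over the positions of the regulatory deletions from $\xi'$ during $[0,T]$. Every particle of $\xi_T\setminus\xi'_T$ is such a deleted particle or a later descendant of one. The branching property at the deletion times and Lemma 6(a) give
$$\mathbb E\langle h_0,\xi_T\setminus\xi_T'\rangle\le C\,\mathbb E\mathcal D. \tag{5.2}$$

We claim that in (I) and (III),
$$\mathbb E\mathcal D\le CN^{-p}\int_0^T\mathbb E\sum_{z\in\xi_t}h(x)\,\xi_t(U(z))^p\,dt. \tag{5.3}$$

In (III), a child of $z$ has weight at most $Ch(x)$. It is deleted with probability $1-\psi(u)/u\le(Au)^p$, where $u\le\|a\|_\infty\,\xi_t(U(z))/N$. This gives (5.3).

In (I) we have $p=1$. Deletions occur at rate at most $N$, and only when $|\xi'_t|=N$. Since $h$ is increasing, the deleted weight is at most the average weight of the $\lceil N/2\rceil$ leftmost particles of $\xi'_t$. Each of these has $\xi_t(U(z))\ge N/2$. This again gives (5.3).

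To estimate (5.3), fix a particle of $\xi_t$ and split $\xi_t$ into the following families:

* the particle itself;
* the descendants of the other initial particles;
* for each birth event on its ancestral line, the descendants of the branch that the line does not follow.

Given the ancestral line and its birth events, the families of the last two kinds are killed free processes. Apply $(\sum n_i)^p\le\sum n_i^p$ to the families, and then conditional Jensen's inequality to each one. Births occur at rate 1, so the integral in (5.3) is at most $CTZ+E_1+E_2$, where
$$E_1=\sum_{z_0\in\zeta}\int_0^T\!dt\int P_t(z_0,dz)\,h(x)\Big(\sum_{z_0'\in\zeta}P_t(z_0',U(z))\Big)^p,$$
$$E_2=\sum_{z_0\in\zeta}\int_0^T\!du\!\int\! P_u(z_0,dz')\!\int\!\Pi(z';dz_1,dz_2)\int_0^T\!dt\!\int\! P_t(z_1,dz)\,h(x)\,P_t(z_2,U(z))^p .$$

In (II) we have $p=1$, and
$$\mathbb E\mathcal D\le N^{-1}\,\mathbb E\sum_{\text{pairs in }\xi}\int_0^Th\,d\ell .$$
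Group the pairs by their distinct initial ancestors, or by the birth event at which their lines separate. For two independent families, the expected sum of $\int h\,d\ell$ over pairs with one member in each is the space-time integral of $h$ against the product of their mean densities. Thus $\mathbb E\mathcal D\le N^{-1}(E_1+E_2)$, with each $P_t(\cdot,U(z))$ replaced by the density at $x$. Lemma 6(c) covers both versions, so the next step applies to all three models.

*Step 3: bounding the loss.* Every $z_0\in\zeta$ has $x_0\ge\alpha L$. Lemmas 6(c) and 7 therefore give
$$E_1\le CZ^p\sum_{z_0\in\zeta}e^{x_0}I(z_0)\le CZ^{1+p}L^{-p\beta}.$$
In $E_2$, the integral over $t$ and $z$ is at most $Ch(x_2)^pe^{x_1}I(z_1)$. By Lemma 7, (4.2) and $\int_0^Tk_0\le C$,
$$\begin{aligned}E_2&\le C\sum_{z_0\in\zeta}e^{x_0}\int_0^T\!du\int Q_u(z_0,dz')\,\phi(x')^2e^{px'}\big(L^{-p\beta}+L^4e^{-\delta x'}\big)\\&\le CZe^{p\Lambda}\big(L^{-p\beta}+L^4e^{-\delta\Lambda}\big)\ \le\ CZe^{p\Lambda}L^{-p\beta}.\end{aligned}$$
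Using (2.1) and $e^{-pj}\ge L^{-10}$, we obtain
$$\mathbb E\mathcal D\le CZ\Big[\frac T{N^p}+\Big(\frac Z{NL^\beta}\Big)^p+\Big(\frac{e^\Lambda}{NL^\beta}\Big)^p\Big]\le CZe^{-pj}. \tag{5.4}$$

*Step 4: the new seed.* Combine (5.1), (5.2), (5.4) and Markov's inequality. With probability at least $1-Ce^{-pj}$,
$$\langle h_0,\xi_T'\rangle\ge c_1Z/4\ge ce^{L-j}.$$
We have $h_0\le Le^x$ and $j=O(\log L)$. So on this event, the particles of $\xi'_T$ in the support of $h_0$ form a $(-j-C)$-seed in the moving frame. By Lemma 2, the frame has moved by $V_\Lambda T\ge V_LT-C(1+j)$. $\square$

We also need to create a seed from an arbitrary configuration.

**Lemma 9.** *For every nonempty $\eta$, $\ \mathbb P_\eta\big(S(\eta_T)\ge R(\eta)-2T\big)\ge1/2$.*

*Proof.* Assume $R(\eta)=0$ and put $t_0=L/3$. By Lemma 1, we may keep only the rightmost particle and delete all newborns until time $T-t_0$.

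Consider the free process generated by this particle during the remaining time. Its final size $n$ is geometric with mean $e^{L/3}$. With probability $1-o(1)$, we have $e^{L/3}/L\le n\le N$, so no regulatory deletion occurs in (I). In (II) and (III), the expected number of regulatory deletions is at most $Ct_0\,\mathbb En^2/N=o(1)$.

With probability $1-o(1)$, all these particles end in $\{|x|\le T\}$. Indeed, the displacement before time $T-t_0$ is $O(\sqrt T)$ in probability, and a free process started at $0$ has expected total $e^{|x|}$-weight at most $2e^{v_*t_0}$ at time $t_0$.

On these events, some slab $\{x_0\le x\le x_0+1\}$ with $x_0\ge-T$ contains at least $e^{L/4}$ particles. They form an $(x_0-3L/4)$-seed. $\square$

**Proof of the lower bound.** Put $F=\max\{S,\ R-L^4\}$, so that $F\le R$. We claim that for every nonempty $\eta$,
$$\mathbb E_\eta F(\eta_T)\ge F(\eta)+V_LT-C. \tag{5.5}$$

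Suppose first that $F(\eta)=S(\eta)$. Translate so that $\eta$ dominates a $0$-seed and $F(\eta)\le1$. Then $R(\eta)\ge0$. Let $\Delta=(V_LT-F(\eta_T))_+$. Proposition 8 gives
$$\mathbb P(\Delta>C(1+j))\le Ce^{-pj}\qquad\text{for }0\le j\le j_*:=10d\log L .$$
Hence $\mathbb E[\Delta\wedge C(1+j_*)]\le C'$. By (2.2) and $F\ge R-L^4$, we have $\|\Delta\|_2\le CL^4$. Cauchy–Schwarz gives
$$\mathbb E[\Delta;\ \Delta>C(1+j_*)]\le CL^4e^{-pj_*/2}=CL^{-1}.$$
Thus $\mathbb E\Delta\le C$, which proves (5.5) in this case.

Otherwise $F(\eta)=R(\eta)-L^4$. Translate so that $R(\eta)=0$, and let $\mathcal G$ be the event in Lemma 9. Then
$$F(\eta_T)-F(\eta)\ge(L^4-2T)\mathbf 1_{\mathcal G}-(-R(\eta_T))_+ .$$
By (2.2), the right side has expectation at least $(L^4-2T)/2-\sqrt{2T}\ge V_LT$. This proves (5.5).

By the Markov property,
$$\mathbb ER(\eta_{nT})\ge\mathbb EF(\eta_{nT})\ge F(\eta_0)+n(V_LT-C).$$
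Since $R(\eta_t)/t\to v_N$ in probability and its positive part is uniformly integrable,
$$v_N\ge\limsup_{n\to\infty}\frac{\mathbb ER(\eta_{nT})}{nT}\ge V_L-CL^{-3}.$$
Together with (3.6) and Lemma 2, this proves the Theorem. $\blacksquare$

## References

1. V. Bezborodov, L. Di Persio, T. Krüger, M. Lebid, T. Ożański, *Asymptotic shape and the speed of propagation of continuous-time continuous-space birth processes*, arXiv:1609.04070.
2. J. Bérard, J.-B. Gouéré, *Brunet–Derrida behavior of branching-selection particle systems on the line*, Comm. Math. Phys. 298 (2010).
3. J. Berestycki, N. Berestycki, J. Schweinsberg, *The genealogy of branching Brownian motion with absorption*, Ann. Probab. 41 (2013).
4. N. Berestycki, L. Z. Zhao, *The shape of multidimensional Brunet–Derrida particle systems*, arXiv:1305.0254.
5. É. Brunet, B. Derrida, *Shift in the velocity of a front due to a cutoff*, Phys. Rev. E 56 (1997).
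6. É. Brunet, B. Derrida, A. H. Mueller, S. Munier, *Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts*, Phys. Rev. E 73 (2006), 056126.
7. R. Durrett, D. Remenik, *Brunet–Derrida particle systems, free boundary problems and Wiener–Hopf equations*, Ann. Probab. 39 (2011).
8. D. Flynn, *Brownian bees with drift: finding the criticality*, arXiv:2304.14079.
9. M. V. Kozlov, *On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment*, Theory Probab. Appl. 21 (1976).
10. P. Maillard, *Speed and fluctuations of N-particle branching Brownian motion with spatial selection*, Probab. Theory Related Fields 166 (2016).
11. P. Maillard, S. Penington, *Branching random walk with non-local competition*, arXiv:2209.14653.
12. J. Mercer, *Branching Brownian motion with rank-based selection and reaction-diffusion equations*, arXiv:2605.04860.
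13. C. Mueller, L. Mytnik, J. Quastel, *Effect of noise on front propagation in reaction-diffusion equations of KPP type*, Invent. Math. 184 (2011).
14. C. Mueller, R. Sowers, *Random travelling waves for the KPP equation with noise*, J. Funct. Anal. 128 (1995).
15. V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.
16. T. Shiga, *Stepping stone models in population genetics and population dynamics*, in Stochastic Processes in Physics and Engineering, Reidel, 1988.
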